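\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem*{keylem}{Key Lemma}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bN}{\mathbf N}
\newcommand{\tN}{\widetilde{\mathbf N}}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\lt}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\oh}{\mathcal O}
\newcommand{\sA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
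\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sHom}{\mathcal H\!om}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\re}{Re}

\title{Quantum cohomology, $K$-theory, and 3d mirror symmetry of branes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bN$ be a representation of a connected reductive group $G$. Chan, Chan and Lam transform a smooth $G$-variety proper over $\bN$ into a module over the quantized Coulomb branch, namely its equivariant quantum cohomology. We prove that, with holomorphic functions of the equivariant parameters as coefficients, this transformation of 3d branes is a functor on $K$-theoretic correspondences over $\bN$. For every $(G,\bN)$, it induces an equivalence between the category of all Coulomb branch modules and an explicit quotient of the category of modules over a $K$-theoretic Steinberg algebra on the Higgs side. No quotient is needed if the centre of $G$ contracts $\bN$. We also prove full faithfulness theorems and show that the functor realizes symplectic duality. The main geometric step identifies the holomorphic flat sections of the equivariant quantum connection with equivariant $K$-theory with supports.
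\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{Background and the main results}

A connected complex reductive group $G$ and a representation $\bN$ determine a Higgs stack $T^*[\bN/G]$ and a quantized Coulomb branch algebra \cite{BFN}. We write $\sA$ for the latter at $\hbar=1$. A \emph{brane} will mean a smooth semiprojective $G$-variety $X$ with an equivariant proper map $f\colon X\to\bN$. Building on \cite{Tel,GMP}, Chan, Chan and Lam \cite{CCL} proved that shift operators make $QH_G(X)$ an $\sA$-module. They interpret $X\mapsto QH_G(X)$ as 3d mirror symmetry of boundary conditions.

Mirror symmetry should match categories of boundary conditions, and such a categorical picture is anticipated in \cite[\S6.5]{CCL}. On the Higgs side, the morphisms from $X$ to $Y$ should be equivariant coherent sheaves on $X\times_\bN Y$ \cite{KR}. The construction of \cite{CCL} concerns objects only. It leaves open whether Higgs morphisms act on quantum cohomology, whether they account for the Coulomb morphisms, and which Coulomb branch modules are reached. We answer these questions at the level of $K$-theory.

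\subsubsection*{The mirror functor}
Let $T$ be a maximal torus, with Lie algebra $\lt$, coweight lattice $\Lambda$ and Weyl group $W$. Put $\fc=\lt/W$ and $C=T/W$. An \emph{analytic $\sA$-module} is a sheaf of modules over the holomorphic functions on $\fc$, with a compatible action of $\sA$ (Definition~\ref{df:analytic}). Every $\sA$-module has an analytification, and Gelfand--Tsetlin modules are already analytic.

Let $\bQ(X)$ be the sheaf on $\fc$ of flat sections of the quantum connection which are formal in the Novikov variable and holomorphic in the equivariant parameters (Definition~\ref{df:Q}). If $-K_X$ is ample, it is the analytification of $QH_G(X)$ at a numerical value of the Novikov variable (Proposition~\ref{prop:fano}). Working with flat sections lets us treat all branes without a convergence hypothesis.

For $a\in\lt$, let $\bN_a$ be the sum of the weight spaces $\bN_\eta$ with $\eta(a)\in\Z_{\le0}$. Using topological $K$-theory, set
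\[
\cK(X,Y)=K_G(X\times_\bN Y)\otimes_{\C[C]}\oh_C .
\]

\begin{introthm}\label{thm1}
For every brane $X$ and every $a\in\lt$, the Gamma class identifies the stalk of $\bQ(X)$ at the image of $a$ with
\[
\bigl(K_T(f^{-1}\bN_a)\otimes_{\C[T]}\oh_{\lt,a}\bigr)^{W_a}.
\]
The shift operators become translations in $\lt$, and $\bQ(X)$ is an analytic $\sA$-module. Convolution defines maps
\begin{equation}\label{eq:functor}
\cK(X,Y)\longrightarrow\sHom_\sA(\bQ(X),\bQ(Y))
\end{equation}
which make $\bQ$ a functor.
\end{introthm}

Nothing is assumed about the fixed loci or the one-dimensional orbits of $T$. One consequence is a description of the algebraic $\sA$-module $QH_G(X)$ which involves no curve counting (Corollary~\ref{cor:model}).

\subsubsection*{The equivalence}
For $\lambda\in\Lambda$, let $P_\lambda\subset G$ and $V_\lambda\subset\bN$ be the parabolic subgroup and the subspace on which $\lambda$ has nonpositive weights. We call $X_\lambda=G\times_{P_\lambda}V_\lambda$ a \emph{Springer brane}. Let $\tN$ be the disjoint union of the $X_\lambda$, with one $\lambda$ from each face of the arrangement of root and weight hyperplanes. Its Steinberg algebra is $\cZ=\cK(\tN,\tN)$. Every brane $X$ gives a right $\cZ$-module $\cK(\tN,X)$.

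\begin{introthm}\label{thm2}
For every $(G,\bN)$, the functor
\[
\Psi=-\otimes_\cZ\bQ(\tN)\colon\ \Mod(\cZ)\longrightarrow\Mod^\an(\sA)
\]
is exact and sends $\cK(\tN,X)$ to $\bQ(X)$ for every brane $X$. It induces an equivalence
\[
\Mod(\cZ)/\ker\Psi\ \simeq\ \Mod^\an(\sA).
\]
The kernel is given explicitly by \eqref{eq:stalk}, and it vanishes over a neighbourhood of $1\in C$. If some central cocharacter of $G$ is positive on all weights of $\bN$, then $\Psi$ is an equivalence, and it matches the coherent objects.
\end{introthm}

The last condition holds for pure gauge theories and for framed quivers without oriented cycles. It holds for any $\bN$ once the dilations are included in $G$. Under it, every coherent analytic $\sA$-module is, locally on $C$, the cokernel of a $K$-theoretic correspondence between quantum cohomologies.

\subsubsection*{Morphisms}
Call $\lambda$ \emph{generic} if no root and no nonzero weight of $\bN$ vanishes on it.

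\begin{introthm}\label{thm3}
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $(G,\bN)$, the map \eqref{eq:functor} is an isomorphism when $X=X_\lambda$ with $\lambda$ generic and $Y$ is arbitrary.
\item If the weights of $\bN$, listed with multiplicity, are nonzero and pairwise non-proportional, then for all $X,Y$ the map \eqref{eq:functor} identifies its target with the reflexive hull of $\cK(X,Y)$.
\item If $\bN=0$, or if $(G,\bN)$ comes from an unframed Dynkin quiver, then \eqref{eq:functor} is an isomorphism for all $X,Y$.
\end{enumerate}
\end{introthm}

Part (b) covers every loop-free quiver theory in which the framing and edge tori are included in $G$. Some hypothesis on $\bN$ is necessary there (Example~\ref{ex:lines}). We also show that $\bQ(X)$ splits along the integral weights according to the decomposition theorem for $f$. The simple perverse sheaves occurring in Springer branes go to the projective covers of the simple Gelfand--Tsetlin modules (Corollary~\ref{cor:koszul}). This exchange of simples and projectives is the one expected from symplectic duality.

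These results have two limits. They concern the $K$-theory of the expected 2-category, which we do not construct. They also hold at $\hbar=1$, so they do not describe the semiclassical Lagrangians of \cite{CCL}.

\subsection*{The construction of the functor}
Let $\MM$ be the fundamental solution of the quantum connection, $\omega$ an ample class, and $\gamma(TX)$ the Gamma class. A class $k\in K_T(X)$ gives the flat section
\[
\Pi(k)=\MM\,q^\omega\,\gamma(TX)\Ch(k).
\]
Both $\MM$ and $\gamma(TX)$ can have poles along infinitely many hyperplanes in $\lt$.

\begin{keylem}[= Lemma~\ref{lem:key}]
If $k$ is supported on $f^{-1}\bN_a$, then $\Pi(k)$ has no pole at $a$.
\end{keylem}

For $a=\nu/m$ with $\nu\in\Lambda$, we express $\Pi(k)$ as a count of sections of an $X$-bundle over $\PP(1,m)$. This is a shift operator for the fractional cocharacter $a$. The support condition makes the relevant evaluation map proper. A determinant computation then gives Theorem~\ref{thm1}. A second determinant computation shows that suitable summands of $\bQ(X_\lambda)$ are free $\sA$-modules, and this gives Theorem~\ref{thm2}.

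\subsection*{Relations with other constructions}

\subsubsection*{Gamma classes}
The sections $\Pi(k)$ are due to Iritani \cite{Iri09} and Katzarkov--Kontsevich--Pantev \cite{KKP}. See \cite{CIJ} for the equivariant version and \cite{Iri17} for the relation with shift operators. For projective spaces and cotangent bundles of type~A flag varieties, Tarasov and Varchenko \cite{TV1,TV2} parametrized solutions by equivariant $K$-theory using explicit integrals. The Key Lemma is related to the residue recursions of Givental and Brown \cite{Giv,Bro}. The use of properness to exclude poles follows Aganagic--Okounkov \cite{AO} and \cite{CCL}. Seidel spaces over orbifold spheres appear in \cite{TW}.

\subsubsection*{Steinberg algebras}
Webster \cite{Web1,Web2}, using in part an argument of Nakajima, described Gelfand--Tsetlin modules over $\sA$ by homological Steinberg algebras. Restricted to such modules, the abstract equivalence in Theorem~\ref{thm2} is a form of his result. The new points are that the equivalence is global on $C$, that quantum cohomology implements it, and that it computes the image of every brane. The passage from $\lt$ to $T$ is analogous to that from Yangians to quantum loop algebras \cite{GTL}.

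\subsubsection*{Categories of branes}
The idea that boundary conditions explain symplectic duality comes from \cite{BDGH}. For abelian theories, equivalences of 2-categories were proved in \cite{GHM,GH}, by methods which do not involve quantum cohomology. A transformation of branes through 2d mirror symmetry is studied in \cite{CL}, and an Iwahori version of the shift operators in \cite{CCCL}.

\subsection*{Structure of the paper}
Sections~\ref{sec:coulomb} and~\ref{sec:K} set up the Coulomb and Higgs sides. Section~\ref{sec:flat} proves the Key Lemma and Theorem~\ref{thm1}. Section~\ref{sec:equiv} proves Theorems~\ref{thm2} and~\ref{thm3}. Section~\ref{sec:app} contains applications and examples.

\subsubsection*{Conventions}
Cohomology and $K$-theory have complex coefficients and include odd classes. Semiprojective is meant as in \cite[\S3.1]{CCL}: projective over an affine variety, with a contracting $\C^\times$-action that commutes with $G$. We allow finite disjoint unions. Characters are viewed as linear forms on $\lt=\Lambda\otimes\C$, and $z$ is the variable in $\lt$. We put $s_a=\exp(2\pi ia)\in T$ and write $\pi\colon\fc\to C$ for the induced map. A bar denotes the image of a point in $\fc$ or $C$, and $W_a$ is the stabilizer of $a$. Holomorphic and meromorphic functions are denoted by $\oh$ and $\cM$.

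\section{Coulomb branches}\label{sec:coulomb}

\subsubsection*{Difference operators}
For $\mu\in\Lambda$, put $(t^\mu\phi)(z)=\phi(z+\mu)$. Localization embeds $\sA$ in the $W$-invariant part of $\bigoplus_\mu\C(\lt)t^\mu$. By \cite[\S5]{BFN} and \cite[Proposition~1.4]{CCL}, the $\C[\lt]$-module $\sA'=\C[\lt]\otimes_{\C[\fc]}\sA$ has a basis indexed by $\Lambda$ which is triangular for the Bruhat order. The leading terms are $c_\mu t^\mu$, where
\begin{equation}\label{eq:cmu}
c_\mu=\frac{\prod_\eta\prod_{\eta(\mu)\le j<0}(\eta+j)}{\prod_\alpha\prod_{j_\alpha\le j<\alpha(\mu)}(\alpha+j)} .
\end{equation}
Here $\eta$ runs over the weights of $\bN$ with multiplicity, and $\alpha$ over all roots. We set $j_\alpha=0$ for $\alpha>0$ and $j_\alpha=1$ for $\alpha<0$. The denominator is the Euler class of the tangent space to the Iwahori orbit of $t^\mu$. The numerator is the Euler class of $t^\mu\bN[[t]]/(t^\mu\bN[[t]]\cap\bN[[t]])$.\footnote{The list of weights of this quotient displayed in \cite[\S1]{CCL} indexes the loop rotation part differently. Formula \eqref{eq:cmu} is read off from the quotient itself, and it is the form consistent with \cite[Remark~5.16]{CCL}.}

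\subsubsection*{Analytic modules}
As a $\C[\fc]$-bimodule, $\sA$ is an increasing union of coherent sheaves $\sA_i$ on $\fc\times\fc$. Their supports are finite over both factors and lie in $\fc\times_C\fc$. For a sheaf $M$ of $\oh_\fc$-modules, put
\[
\sA\circ M=\varinjlim_i\ \mathrm{pr}_{1*}(\sA_i^\an\otimes\mathrm{pr}_2^*M).
\]
The product of $\sA$ makes this functor a monad.

\begin{df}\label{df:analytic}
An \emph{analytic $\sA$-module} is an $\oh_\fc$-module $M$ with a unital associative action $\sA\circ M\to M$.
\end{df}

Such modules can be restricted to $\pi^{-1}(U)$ for $U\subset C$ open, so their homomorphisms form a sheaf $\sHom_\sA$ on $C$. Write $\sA(\bar b,\bar a)$ for the analytic stalk of $\sA$ at $(\bar b,\bar a)$. Then
\begin{equation}\label{eq:monad}
(\sA\circ M)_{\bar b}=\bigoplus_{\bar a}\sA(\bar b,\bar a)\otimes_{\oh_{\bar a}}M_{\bar a}.
\end{equation}
Put $\sA'(b,\bar a)=\oh_b\otimes_{\oh_{\bar b}}\sA(\bar b,\bar a)$.

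\begin{lem}\label{lem:stalk}
The module $\sA'(b,\bar a)$ is obtained from $\oh_b\otimes_{\C[\lt]}\sA'$ by deleting the terms $t^\mu$ with $b+\mu\notin Wa$. It has a triangular $\oh_b$-basis with leading terms $c_\mu t^\mu$, for $b+\mu\in Wa$.
\end{lem}

\begin{proof}
It is the summand of $\oh_b\otimes\sA'$ on which the right action of $\C[\fc]$ is supported at $\bar a$. Taking this summand is exact. The graded piece $\oh_b\,c_\mu t^\mu$ of the Bruhat filtration is supported at the image of $b+\mu$.
\end{proof}

\section{Branes and $K$-theory}\label{sec:K}

\subsection{Correspondences}
For a closed invariant subvariety $Z$ of a smooth variety $Y$, let $K_T(Z)$ be the equivariant topological $K$-theory of the pair $(Y,Y\setminus Z)$. It does not depend on $Y$, and $K_G(Z)=K_T(Z)^W$ when $G$ acts. For branes $f\colon X\to\bN$ and $g\colon Y\to\bN$, a class $\kappa\in K_T(X\times_\bN Y)$ acts by $k\mapsto\mathrm{pr}_{Y*}(\kappa\otimes\mathrm{pr}_X^*k)$. It sends $K_T(f^{-1}V)$ to $K_T(g^{-1}V)$ for every $T$-submodule $V\subset\bN$.

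We use two standard facts. Let $s\in T$, and identify $\oh_{T,s}$ with $\oh_{\lt,0}$ by $z\mapsto s\exp(2\pi iz)$.
\begin{enumerate}[label=(K\arabic*)]
\item Restriction to $Y^s$ and the Chern character give a natural isomorphism \cite{Ros}
\[
\ch_s\colon K_T(Z)\otimes\oh_{T,s}\xrightarrow{\ \sim\ }H_T(Y^s,Y^s\setminus Z)\otimes\oh_{\lt,0}.
\]
In particular, the left side depends only on $Z^s$.
\item Correcting $\ch_s$ by the Riemann--Roch factors gives an isomorphism
\[
K_T(X\times_\bN Y)\otimes\oh_{T,s}\cong\Ext_T^\bullet(f_*\C_{X^s},g_*\C_{Y^s})\otimes\oh_{\lt,0}.
\]
It respects composition, the actions on groups with supports, and the stabilizer of $s$ in $W$ \cite[\S\S5.11, 8.6]{CG}.
\end{enumerate}

\subsection{The Gamma class and the lattice $\cL(X)$}
The function
\[
\gamma(x)=e^{\pi ix}\,\Gamma(1-x)
\]
has no zeros, has simple poles exactly at the positive integers, and satisfies $\gamma(x)=x\gamma(x+1)$. On a component $F$ of $X^T$, each equivariant Chern root of $TX$ has the form $\rho=\chi(z)+\rho_0$, with $\chi$ a character and $\rho_0$ nilpotent. Put $\gamma(TX)|_F=\prod_\rho\gamma(\rho)$. Normalize the Chern character by $\Ch(L)=\exp(2\pi i\,c_1^T(L))$. By localization we get a $W$-equivariant isomorphism
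\[
\gamma(TX)\Ch\colon\ K_T(X)\otimes\cM_\lt\xrightarrow{\ \sim\ }H(X^T)\otimes\cM_\lt=H_T(X)\otimes\cM_\lt .
\]
The module $H_T(X)=\C[\lt]\otimes_{\C[\fc]}H_G(X)$ is free \cite[Proposition~3.1]{CCL}. Define
\[
\cL(X)_a=K_T(f^{-1}\bN_a)\otimes_{\C[T]}\oh_a .
\]

\begin{lem}\label{lem:lattice}
The modules $\cL(X)_a$ are the stalks of a locally free subsheaf $\cL(X)$ of $K_T(X)\otimes\cM_\lt$ of full rank. In bases of $\cL(X)_a$ and $H_T(X)\otimes\oh_a$, the determinant of $\gamma(TX)\Ch$ is a unit of $\oh_a$.
\end{lem}

\begin{proof}
Put $s=s_a$. Choose $\nu\in\Lambda$ with the same signs as $\re a$ on all weights of $\bN$ and of $TX|_{X^T}$. Then $(X^s)^\nu$ is the zero set $X^a$ of the vector field $a$. Indeed, every component of either set contains a $T$-fixed point, and the two sets agree near such a point.

Since $f$ is proper, $X^s\cap f^{-1}\bN_a$ consists of the $x\in X^s$ for which $\lim_{\zeta\to\infty}\nu(\zeta)x$ exists. By Bia\l ynicki-Birula, it has a filtration by closed invariant subsets whose strata are affine bundles over the components $F'$ of $X^a$. By (K1), the stratum over $F'$ contributes
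\[
K_T(F')\otimes\oh_a\xrightarrow[\ \sim\ ]{\Ch}H_T(F')\otimes\oh_a .
\]
The direct sum of the right sides is $H_T(X)\otimes\oh_a$, so these modules are free. The connecting maps of the filtration vanish over $\cM_a$ by localization, hence they vanish. Thus $\cL(X)_a$ is free and spans $K_T(X)\otimes\cM_a$.

The map $\gamma(TX)\Ch$ is block triangular for this filtration. Its block at $F'$ is the isomorphism above, multiplied by
\[
\prod_\rho\gamma(\rho)\prod_{\rho:\ \chi(a)\notin\Z_{\le0}}(1-e^{-2\pi i\rho}).
\]
The second product is the $K$-theoretic Euler class of the normal bundle of the stratum in $X$. Its zeros cancel the poles of the first product exactly, so the block is invertible.

Finally, for $a_1$ near $a$ we have $\bN_{a_1}=(\bN_a)^{s_{a_1}}$. By (K1), $\cL(X)$ therefore agrees with $K_T(f^{-1}\bN_a)\otimes\oh$ near $a$.
\end{proof}

\section{Flat sections and fractional shift operators}\label{sec:flat}

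\subsection{Quantum cohomology}
Fix the class $\omega\in H_G^2(X)$ of an ample equivariant line bundle. On a component $F\subset X^T$ it is the sum of a character $\omega_F(z)$ and a nilpotent class. In the constructions of \cite{CCL}, set $\hbar=1$, $\tau=0$ and $q^\beta=q^{\langle\omega,\beta\rangle}$. Then $QH_G(X)=H_G(X)(\!(q)\!)$.

The fundamental solution is $\MM=\sum_{n\ge0}q^n\MM_n$, where $\MM_0=\mathrm{id}$ and
\[
\MM_n(\phi)=\sum_{\omega\cdot d=n}\ev_{2*}\Bigl(\frac{\ev_1^*\phi}{1-\psi_1}\cap[\overline M_{0,2}(X,d)]^\vir\Bigr).
\]
This is computed by $T$-localization. Its entries are rational functions with poles along rational affine hyperplanes. It satisfies
\begin{equation}\label{eq:ode}
q\partial_q\MM=(\omega\star)\,\MM-\MM\,\omega .
\end{equation}

We need the following result \cite[Theorems~1 and~5.6, Remark~5.16, Proposition~5.18]{CCL}. Let $\mathsf S_\mu$ act on $H(F)\otimes\C(\lt)(\!(q)\!)$ by
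\[
\mathsf S_\mu=q^{-\omega_F(\mu)}\prod_\rho\frac{\Gamma(\rho+\chi(\mu))}{\Gamma(\rho)}\ t^\mu,
\]
and put $\bbS_\mu=\MM\mathsf S_\mu\MM^{-1}$. Then for $x=\sum x_\mu t^\mu\in\sA$,
\begin{equation}\label{eq:regular}
\bbS(x)=\sum x_\mu\bbS_\mu\quad\text{preserves } H_G(X)(\!(q)\!).
\end{equation}
This is the action of $\sA$ on $QH_G(X)$.

\subsubsection*{Formal flat sections}
Let $\cN_a$ be the ring of formal sums $\sum_r\phi_rq^r$ with $\phi_r\in\oh_a[[\ell]]$, where $r$ runs over finitely many sets of the form $r_0+\Z_{\ge0}\subset\C$. The variable $\ell$ stands for $\log q$. At the point $a$ we expand
\[
q^\omega|_F=q^{\omega_F(a)}\exp\bigl(\ell(\omega|_F-\omega_F(a))\bigr).
\]
By \eqref{eq:ode}, $\MM q^\omega v$ is flat for $q\partial_q-\omega\star$, for every meromorphic section $v$ of $H_T(X)$. We call it \emph{holomorphic at $a$} if it lies in $H_T(X)\otimes\cN_a$.

\begin{df}\label{df:Q}
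A section of $\bQ(X)$ over $U\subset\fc$ is a flat section $\MM q^\omega v$, with $v$ meromorphic and $W$-invariant on the preimage of $U$, which is holomorphic at every point of this preimage.
\end{df}

Put $\Pi=\MM q^\omega\gamma(TX)\Ch$. Since $\Gamma(x)\gamma(x)$ is periodic, we have
\begin{equation}\label{eq:intertwine}
\bbS_\mu\circ\Pi=\Pi\circ t^\mu ,
\end{equation}
where $t^\mu$ acts on the second factor of $K_T(X)\otimes_{\C[T]}\cM_\lt$.

\subsection{Cancellation of poles}

\begin{lem}\label{lem:key}
For every $a\in\lt$ and $k\in K_T(f^{-1}\bN_a)$, the section $\Pi(k)$ is holomorphic at $a$.
\end{lem}

\begin{proof}
We view a class on $F$ as a meromorphic class on $X$ which vanishes on the other components of $X^T$. The coefficient of $q^r$ in $\Pi(k)$ is the finite sum
\begin{equation}\label{eq:coeff}
\sum_{(n,F):\ n+\omega_F(a)=r}\MM_n\Bigl(\exp\bigl(\ell(\omega-\omega_F(a))\bigr)\,\gamma(TX)\Ch(k)\big|_F\Bigr).
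\end{equation}

\emph{Step 1: reduction to rational $a$.} Let $L$ be the smallest rational affine subspace containing $a$. The hyperplanes $\eta\in\Z$ and $\omega_F-\omega_{F'}\in\Z$ form a locally finite family. Choose a rational point $a_1\in L$ which lies only on those members that contain $L$. Then $\bN_{a_1}=\bN_a$, and the pairs $(n,F)$ are grouped in the same way at $a$ and at $a_1$. Corresponding sums \eqref{eq:coeff} differ by a scalar factor $e^{c\ell}$. Their polar divisors are rational affine hyperplanes, and any such hyperplane through $a$ passes through $a_1$. So we may assume $a=\nu/m$, with $\nu\in\Lambda$ and $m\ge2$. Put $s=s_a$.

\emph{Step 2: the moduli space.} Let $\cP=\PP(1,m)$. For a $T$-variety $Y$, put
\[
E(Y)=\bigl[\bigl((\C^2\setminus0)\times Y\bigr)/\C^\times\bigr]\longrightarrow\cP,\qquad
\zeta\cdot(u,v,x)=(\zeta u,\zeta^mv,\nu(\zeta)x).
\]
The point $0=\{v=0\}$ is an ordinary point with coordinate $y=v/u^m$, and $\infty=\{u=0\}$ is $B\mu_m$. Let $\mathbb T=T\times\C^\times_\hbar$ act, with the second factor scaling $v$. The Lie algebra element $(z,\hbar)$ acts on the fibre over $0$ through $z$, and on the fibre over $\infty$ through $z-\hbar a$. The tangent line $T_0=T_0\cP$ has weight $\hbar$. The subgroup $H=\{(\nu(\zeta),\zeta^m)\}$ has Lie algebra $\C(a,1)$ and fixes the fibre over $\infty$ pointwise.

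Consider genus zero twisted stable maps $\Sigma\to E(X)$ \cite{AV,AGV} of degree one over $\cP$ and of $\omega$-degree $r$, with an ordinary marking $p_0$ and a $\mu_m$-marking $p_\infty$. Let $M_r$ be the open substack on which $\Sigma\to\cP$ is an isomorphism near $\infty$. It is of finite type and has a $\mathbb T$-equivariant virtual class.

On the fixed locus $M_r^H$, the marking $p_0$ and all vertical components lie over $0$. The horizontal component is constant in the chart $v=1$, with some value $x\in X^s$. In the chart $u=1$ it is $y\mapsto\nu(y^{1/m})x$. We obtain evaluation maps
\[
\ev_0\colon M_r^H\to X,\qquad\ev_\infty\colon M_r^H\to X^s .
\]
They are equivariant after passing to the $m$-fold cover of $\C^\times_\hbar$.

\emph{Step 3: $\ev_0$ is proper on $Z=\ev_\infty^{-1}(f^{-1}\bN_a)$.} Take a point of $Z$ and write $f(x)=\sum\xi_\eta$ as a sum of weight vectors. The image of its horizontal component in $E(\bN)$ is $y\mapsto\sum y^{\eta(a)}\xi_\eta$. This is regular at $y=0$, so only weights with $\eta(a)\ge0$ occur. Since $f(x)\in\bN_a$, only weights with $\eta(a)=0$ occur. Thus $f(x)$ is fixed by $\nu$, the whole curve lies in $E(f^{-1}(f(x)))$, and $f\circ\ev_0=f\circ\ev_\infty$ on $Z$.

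Now take a family in $Z$ over a punctured disc on which $\ev_0$ extends. Then $f(x)$ extends, and so does $x$, because $f$ is proper. The curves lie in a family of projective stacks over the disc, so they have a stable limit after base change. Over $\cP\setminus\{0\}$, the image of the limit is a constant section. A vertical component there would belong to a contracted tree, attached at one node and carrying at most the marking $p_\infty$. Stability excludes this. Hence the limit lies in $M_r$, and therefore in its closed substack $Z$.

\emph{Step 4: an operator without poles.} Invert the rational linear forms in $(z,\hbar)$ which do not vanish at $(a,1)$. By the localization theorem, $[M_r]^\vir$ is then the pushforward of a unique $\mathbb T$-equivariant Borel--Moore class $c_r$ on $M_r^H$. For $\beta\in H_T(X^s,X^s\setminus f^{-1}\bN_a)$, the class $\ev_\infty^*\beta\cap c_r$ lives on $Z$. By Step~3 we may define
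\[
R_r(\beta)=\ev_{0*}(\ev_\infty^*\beta\cap c_r)\big|_{\hbar=1}\ \in\ H_T(X)\otimes\oh_a .
\]
This map is semilinear for $\phi(z)\mapsto\phi(z-a)$. It therefore extends to classes $\beta$ with coefficients in $\oh_{\lt,0}$.

\emph{Step 5: computation of $R_r$.} We use virtual localization for $\mathbb T$ \cite{GP}. A $\mathbb T$-fixed point of $M_r$ consists of the constant section at a point of some $F\subset X^T$, together with a point of $\overline M_{0,2}(X,d)^T$ attached over $0$ at its first marking. If $d=0$, nothing is attached and $p_0=0$. The constant section has $\omega$-degree $\omega_F(a)$, so $\omega\cdot d+\omega_F(a)=r$.

By the normalization sequence, the horizontal component adds $R\Gamma(\cP,E(TX|_F)(-0))$ to the deformation theory of the attached map. The part coming from $TF$ vanishes, which leaves
\[
B_F=R\Gamma\bigl(\cP,E(N_{F/X})(-0)\bigr).
\]
The remaining new deformations smooth the node and move the attaching point along $\cP$. All these terms are moving, so the fixed obstruction theory is that of $\overline M_{0,2}(X,d)^T$. Let $N_d^\vir$ be the virtual normal bundle of the latter, and let $L_1$ be its first cotangent line. The virtual normal bundle in $M_r$ is
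\[
N_d^\vir+T_0\otimes L_1^{-1}+T_0+B_F\quad(d\ne0),\qquad N_{F/X}+T_0+B_F\quad(d=0).
\]
At $\hbar=1$ we have $e(T_0)=1$ and $e(T_0\otimes L_1^{-1})=1-\psi_1$. Therefore
\begin{equation}\label{eq:R}
R_r(\beta)=\sum_{n+\omega_F(a)=r}\MM_n\Bigl(\frac{\beta|_F(z-a)}{e(B_F)}\Bigr).
\end{equation}

A Chern root $\rho$ of weight $\chi$ gives the line bundle $\oh_\cP(m\chi(a))(-0)$. Its $H^0$ has basis $y^j$ for $0<j\le\chi(a)$, and its $H^1$ has basis $y^j$ for $\chi(a)<j\le0$. The vector $y^j$ contributes the Chern root $\rho-j$. Hence
\[
\frac1{e(B_F)}=\prod_\rho\frac{\gamma(\rho)}{\gamma(\rho-\lfloor\chi(a)\rfloor)} .
\]
The denominator comes from a class on $X^s$. To see this, decompose $TX|_{X^s}$ into the subbundles on which $s$ acts by $e^{2\pi i\theta}$, for $0\le\theta<1$. Let $\Upsilon$ be the product of $\gamma(\theta+\rho)$ over all $\theta$ and all Chern roots $\rho$ of the corresponding subbundle. Since $\gamma$ is holomorphic on $[0,1)$, we have $\Upsilon\in H_T(X^s)\otimes\oh_{\lt,0}$. The denominator above is $\Upsilon|_F(z-a)$.

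Finally, take $\beta=\Upsilon\,\omega^j\ch_s(k)/j!$, which has the required support. We have $\ch_s(k)|_F(z-a)=\Ch(k)|_F(z)$ and $\omega|_F(z-a)=\omega|_F(z)-\omega_F(a)$. So \eqref{eq:R} is the coefficient of $\ell^j$ in \eqref{eq:coeff}. It is holomorphic at $a$ by Step~4.
\end{proof}

\subsection{Functoriality}

\begin{prop}\label{prop:period}
For every $a\in\lt$, the map $\Pi\colon\cL(X)_a\otimes\cN_a\to H_T(X)\otimes\cN_a$ is an isomorphism. Moreover, $\cL(X)_a$ has a $W_a$-invariant basis.
\end{prop}

\begin{proof}
The map is defined by Lemma~\ref{lem:key}, so it suffices to check that its determinant is a unit. This is clear for the factor $q^\omega$, and it holds for $\gamma(TX)\Ch$ by Lemma~\ref{lem:lattice}. By \eqref{eq:ode},
\[
q\partial_q\log\det\MM=\operatorname{tr}(\omega\star)-\operatorname{tr}(\omega).
\]
Hence $\det\MM\in1+q\,\C[\lt][[q]]$.

The group $W_a$ acts trivially on the fibre of $H_T(X)$ at $a$. Since $\Pi$ is equivariant, $W_a$ also acts trivially on the fibre of $\cL(X)$. Averaging a basis gives an invariant basis.
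\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $k\in K_T(X)\otimes\cM_a$. By Proposition~\ref{prop:period}, $\Pi(k)$ is holomorphic at $a$ exactly when the coordinates of $k$ in a basis of $\cL(X)_a$ lie in $\cN_a\cap\cM_a=\oh_a$. So $\Pi$ identifies $\bQ(X)$ with the sheaf of $W$-invariant sections of $\cL(X)$. In particular, $\bQ(X)$ is locally free on $\fc$ and pulls back to $\cL(X)$. By \eqref{eq:intertwine}, $\bbS_\mu$ becomes $t^\mu$.

View a germ in $\bQ(X)_{\bar a}$ as an invariant family of germs at the points of $Wa$, extended by zero. We claim that for $x\in\sA$ its image under $\bbS(x)$ is holomorphic at any point $b$. Each $q$-coefficient of $\bbS(x)$ is a finite sum of translations with rational matrix coefficients, and it preserves $H_G(X)$ by \eqref{eq:regular}. A $W$-invariant finite family of holomorphic germs can be approximated to any order by an element of $H_G(X)$. Since ideals of $\oh_b$ are adically closed, the claim follows. By Lemma~\ref{lem:stalk}, the action of $\sA(\bar b,\bar a)$ by translations therefore sends $\bQ(X)_{\bar a}$ to $\bQ(X)_{\bar b}$. Thus $\bQ(X)$ is an analytic module.

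A section of $\cK(X,Y)$ preserves supports over $\bN$, so it defines a $W$-equivariant map $\cL(X)\to\cL(Y)$. This map is pulled back from $T$. It therefore commutes with every $t^\mu$, and hence with $\sA$. Compatibility with composition is the associativity of convolution.
\end{proof}

From now on we identify $\bQ(X)_{\bar a}$ with $\cL(X)_a^{W_a}$.

\section{The equivalence of categories}\label{sec:equiv}

\subsection{Springer branes}
The ring $K_G(X_\lambda)=\C[T/W_\lambda]$ acts on $X_\lambda$ by diagonal correspondences. For $\bar s\in C$, the identity of $\cK(X_\lambda,X_\lambda)_{\bar s}$ is therefore a sum of orthogonal idempotents, one for each point of $T/W_\lambda$ over $\bar s$. Write $\epsilon_{\lambda,a}$ for the idempotent attached to the image of $s_a$.

\begin{df}
A point $a\in\lt$ is \emph{adapted} to $\lambda$ if the following hold.
\begin{enumerate}[label=(\roman*)]
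\item For each root or weight $\chi$ of $\bN$ with $\chi(a)\in\Z$, the integers $\chi(a)$ and $\chi(\lambda)$ have the same sign in $\{-,0,+\}$.
\item The stabilizer of $s_a$ in $W_\lambda$ is $W_a$.
\end{enumerate}
\end{df}

This is an open condition on $a$. Every $a$ is adapted to any $\lambda$ in the face containing $\re a$. For (ii), note that an element fixing $s_a$ fixes the imaginary part of $a$. If $\lambda$ is generic, then every point of $T$ has the form $s_a$ with $a$ adapted to $\lambda$: add a large multiple of $\lambda$ to any logarithm.

For $w\in W$, let $\delta_w\in K_T(X_\lambda)$ be the class of the fibre $wV_\lambda$ over $wP_\lambda$, and put $\delta=\delta_1$. If $a$ is adapted to $\lambda$, then $V_\lambda^{s_a}=\bN_a$. So $\delta\in\bQ(X_\lambda)_{\bar a}$ by (K1).

\begin{lem}\label{lem:free}
Let $a$ be adapted to $\lambda$, and suppose $\pi(\bar b)=\pi(\bar a)$. Then $x\mapsto x\delta$ is an isomorphism
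\[
\sA(\bar b,\bar a)\xrightarrow{\ \sim\ }\epsilon_{\lambda,a}\bQ(X_\lambda)_{\bar b}.
\]
\end{lem}

\begin{proof}
It suffices to show that $\sA'(b,\bar a)\to\epsilon_{\lambda,a}\cL(X_\lambda)_b$ is an isomorphism, and then to take $W_b$-invariants. Put $s=s_b$.

The $\delta_w$ for $w\in W/W_\lambda$ form a basis of $K_T(X_\lambda)\otimes\cM_b$. The idempotent retains those with $w^{-1}s\in W_\lambda s_a$. Such a coset has a representative $w$ with $wa\in b+\Lambda$, and by (ii) this representative is unique modulo $W_a$. So the retained $\delta_w$ correspond bijectively to the $\mu\in\Lambda$ with $b+\mu\in Wa$, by the rule $b+\mu=wa$. Moreover $t^\mu\delta=\delta_w$. Our map is therefore an inclusion of two $\oh_b$-lattices in the span of these $\delta_w$. We show that their determinants agree.

By Lemma~\ref{lem:stalk}, the source has determinant $\prod_\mu c_\mu$. Let $B_b$ be the Borel subgroup of $(G^s)^\circ$ whose roots are those with $\alpha(b)\in\Z_{<0}$ and the positive roots with $\alpha(b)=0$. Collecting the factors of \eqref{eq:cmu} which vanish at $b$, we find that $c_\mu$ is a unit times
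\begin{equation}\label{eq:leading}
\prod_{\substack{\eta:\ \eta(b)\in\Z_{>0}\\ \eta(wa)\le0}}\bigl(\eta-\eta(b)\bigr)
\prod_{\substack{\alpha\text{ root of }B_b\\ \alpha(wa)>0}}\bigl(\alpha-\alpha(b)\bigr)^{-1}.
\end{equation}

The target is computed from $X_\lambda^s\cap f^{-1}\bN_b$, on which $B_b$ acts. The $B_b$-orbits on $(G/P_\lambda)^s$ are affine cells, one through each point $wP_\lambda$. Over such a cell our space is a vector bundle with fibre $wV_\lambda\cap\bN_b$. This paving gives a basis of $\cL(X_\lambda)_b$ which is triangular in the $\delta_w$. Its leading coefficient at $w$ is the $K$-theoretic Euler class of $wV_\lambda/(wV_\lambda\cap\bN_b)$, divided by that of the tangent space of the cell. The tangent weights are the roots of $B_b$ with $\alpha(w\lambda)>0$.

For a retained $w$, the point $wa\in b+\Lambda$ is adapted to $w\lambda$. By (i), the leading coefficient is again a unit times \eqref{eq:leading}. The idempotent preserves the filtration by cells, so the two determinants agree.
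\end{proof}

\begin{prop}\label{prop:rep}
Let $a$ be adapted to $\lambda$, and put $\bar s=\pi(\bar a)$. For every brane $Y$ and every analytic module $M$, evaluation at $\delta$ gives isomorphisms
\begin{align}
\cK(X_\lambda,Y)_{\bar s}\,\epsilon_{\lambda,a}&\xrightarrow{\ \sim\ }\bQ(Y)_{\bar a},\label{eq:repK}\\
\sHom_\sA(\bQ(X_\lambda),M)_{\bar s}\,\epsilon_{\lambda,a}&\xrightarrow{\ \sim\ }M_{\bar a}.\label{eq:repA}
\end{align}
\end{prop}

\begin{proof}
We have $X_\lambda\times_\bN Y=G\times_{P_\lambda}g^{-1}V_\lambda$. Evaluation at $\delta$ restricts a correspondence to the fibre over $P_\lambda$. It is therefore the induction isomorphism
\[
K_G(X_\lambda\times_\bN Y)\cong K_T(g^{-1}V_\lambda)^{W_\lambda}.
\]
By (ii), its stalk at the image of $s_a$ in $T/W_\lambda$ is $(K_T(g^{-1}V_\lambda)\otimes\oh_a)^{W_a}$. Since $V_\lambda^{s_a}=\bN_a$, this proves \eqref{eq:repK}.

Choose a small ball of adapted points around $a$, for a $W$-invariant metric. Let $D$ be its quotient by $W_a$, and let $U$ be its image in $C$. By (ii), $D$ is a connected component of the preimage of $U$, both in $\fc$ and in $T/W_\lambda$. The second description extends $\epsilon_{\lambda,a}$ to an idempotent $\epsilon$ over $U$. The section $\delta$ over $D$ gives a map of analytic modules
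\[
\sA\circ\oh_D\longrightarrow\epsilon\,\bQ(X_\lambda)
\]
over $\pi^{-1}(U)$. By \eqref{eq:monad}, its stalk at $\bar b$ is the direct sum of the maps of Lemma~\ref{lem:free} for the points of $D$ over $\pi(\bar b)$. So it is an isomorphism. Homomorphisms from the free module $\sA\circ\oh_D$ to $M$ are sections of $M$ over $D$. Shrinking the ball gives \eqref{eq:repA}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}
For a right $\cZ$-module $F$, we have by definition $\Psi(F)=\pi^{-1}F\otimes_{\pi^{-1}\cZ}\bQ(\tN)$. This is an analytic module by Theorem~\ref{thm1}. The right adjoint of $\Psi$ is $\Theta=\sHom_\sA(\bQ(\tN),-)$.

Given $a$, choose $\lambda$ to which it is adapted, and put $\bar s=\pi(\bar a)$. By \eqref{eq:repK}, $\bQ(\tN)_{\bar a}=\cZ_{\bar s}\,\epsilon_{\lambda,a}$. Hence
\begin{equation}\label{eq:stalk}
\Psi(F)_{\bar a}=F_{\bar s}\,\epsilon_{\lambda,a}.
\end{equation}
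So $\Psi$ is exact, and its kernel consists of the modules killed by $\epsilon_{\lambda,a}$ for all adapted pairs. The natural map $\Psi(\cK(\tN,X))\to\bQ(X)$ is \eqref{eq:repK} on stalks. The counit $\Psi\Theta(M)\to M$ is \eqref{eq:repA} on stalks. Both are therefore isomorphisms. An exact functor with a fully faithful right adjoint identifies its target with the Serre quotient by its kernel. This proves the general equivalence.

The point $a=\lambda$ is adapted to $\lambda$, and only one point of $T/W_\lambda$ lies over $1\in C$. So for $\bar s$ near $1$, all the idempotents come from adapted pairs. Thus the kernel vanishes there.

Suppose now that a central cocharacter $\sigma$ is positive on all weights, and let $\Psi(F)=0$. For generic $\lambda'$, all idempotents of $X_{\lambda'}$ come from adapted pairs, so the identity of $X_{\lambda'}$ kills $F$. For arbitrary $\lambda$, choose $\lambda'$ in a chamber whose closure contains $\lambda-\varepsilon\sigma$, with $\varepsilon>0$ small. Then $V_{\lambda'}=V_\lambda$ and $P_{\lambda'}\subset P_\lambda$, so $X_{\lambda'}\to X_\lambda$ is a flag bundle. Pullback followed by pushforward along it is the identity correspondence of $X_\lambda$. Hence this identity also kills $F$. So $F=0$, and $\Psi$ is an equivalence.

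It remains to compare coherence in this case. Near $\bar a$, formula \eqref{eq:stalk} identifies $\Psi(F)$ with the $X_\lambda$-summand of $F$, viewed as a sheaf on $T/W_\lambda$. The map $T/W_\lambda\to C$ is finite, so $\Psi(F)$ is coherent if $F$ is. Conversely, if $\Psi(F)$ is coherent, then so are the summands of $F$ for generic $\lambda'$. The other summands are retracts of these. \qed

\subsection{Proof of Theorem~\ref{thm3}}
(a) For generic $\lambda$, all idempotents come from adapted pairs. Compare \eqref{eq:repK} with \eqref{eq:repA} for $M=\bQ(Y)$.

(b) A homomorphism $\bQ(X)\to\bQ(Y)$ pulls back to a $W$-equivariant map $\cL(X)\to\cL(Y)$. By Lemma~\ref{lem:stalk}, $\sA'(b,\overline{b+\mu})$ contains a nonzero multiple of $t^\mu$. So this map commutes with translations. Thus $\sHom_\sA(\bQ(X),\bQ(Y))$ consists of the $W$-invariant meromorphic maps $K_T(X)\to K_T(Y)$ on $T$ which send $\cL(X)_a$ into $\cL(Y)_a$ for every $a$.

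We claim that if $\dim\bN^s\le1$, then $K_T(X\times_\bN Y)\otimes\oh_{T,s}$ surjects, with torsion kernel, onto the maps which preserve the lattices at all $a$ with $s_a=s$. If $\bN^s=0$, this follows from (K2), since $f_*\C_{X^s}$ and $g_*\C_{Y^s}$ are then sums of shifted constant sheaves on a point.

Let $\bN^s$ be a line of weight $\eta\ne0$, and write $\oh=\oh_{\lt,0}$. Both $\bN_a=0$ and $\bN_a=\bN^s$ occur. The two lattices are the cohomology of $f_*\C_{X^s}$ with and without support at the origin. By the equivariant decomposition theorem \cite{BL}, this complex is a sum of shifts of sheaves of three kinds. They give the following pairs of lattices:
\[
\C_0:\ (\oh\subset\oh),\qquad\C_{\bN^s}:\ (\eta\oh\subset\oh),\qquad j_!\mathcal E:\ (0\subset0).
\]
Here $\mathcal E$ is a nontrivial rank one local system on $\bN^s\setminus0$. Between sheaves of the first two kinds, $\Ext_T^\bullet$ is free of rank one. It is generated by an identity, the restriction $\C_{\bN^s}\to\C_0$, or the Gysin map $\C_0\to\C_{\bN^s}[2]$. These act by $1$, $1$ and $\eta$ respectively, and in each case they generate all maps of the corresponding pairs. The groups $\Ext_T^\bullet$ involving $j_!\mathcal E=j_*\mathcal E$ are computed on $\bN^s\setminus0$, so they are torsion. The claim follows from (K2).

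By the hypothesis on weights, the locus $\dim\bN^s\ge2$ has codimension at least two. Taking $W$-invariants, we see that outside its image, \eqref{eq:functor} identifies the target with $\cK(X,Y)$ modulo torsion. The sheaves $\bQ(X)$ and $\bQ(Y)$ are locally free on the smooth space $\fc$. So homomorphisms between them extend uniquely across codimension two, and the extensions remain $\sA$-linear. As $C$ is normal, the target is the reflexive hull.

(c) If $\bN=0$, then $K_T(X\times Y)\otimes\oh_T$ is locally free by (K1). Hence $\cK(X,Y)$ is reflexive, and (b) applies.

For a Dynkin quiver, each pair $(G^s,\bN^s)$ is a product of pairs of the same kind. By Lusztig \cite{Lus}, every simple $G^s$-equivariant perverse sheaf on $\bN^s$ occurs in the direct image from a variety of representations with an invariant complete flag. These varieties are components of the $X_\lambda^s$ with $\lambda$ generic. By the decomposition theorem and the Weyl invariant part of (K2), the identity of $\cK(X,X)_{\bar s}$ factors through a finite sum of such $X_\lambda$. Now apply (a). \qed

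\section{Applications and examples}\label{sec:app}

\subsection{Quantum cohomology from $K$-theory}
Proposition~\ref{prop:period} also determines the algebraic module of \cite{CCL} at $\hbar=1$.

\begin{cor}\label{cor:model}
The $\sA$-module $QH_G(X)$ is isomorphic to the space of $W$-invariant series $\phi\in H(X^T)\otimes\C(\lt)(\!(q)\!)$ such that
\[
\phi\in\cN_a\cdot q^\omega\gamma(TX)\Ch\bigl(K_T(f^{-1}\bN_a)\bigr)\qquad\text{for all }a\in\lt .
\]
Here $t^\mu$ acts by $\mathsf S_\mu$, and the quantum connection becomes $q\partial_q-\omega$.
\end{cor}

\begin{proof}
The isomorphism is $\phi\mapsto\MM\phi$. The coefficients of $\MM\phi$ are rational, so they are polynomial exactly when $\MM\phi\in H_T(X)\otimes\cN_a$ for all $a$. Apply Proposition~\ref{prop:period}.
\end{proof}

\begin{prop}\label{prop:fano}
Suppose that $-K_X$ is ample, and take $\omega=c_1^G(X)$. For every $\ell\in\C$, evaluation at $q=e^\ell$ identifies $\bQ(X)$ with the analytification of the $\sA$-module $H_G(X)$ at this value of $q$.
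\end{prop}

\begin{proof}
Before $\hbar$ is set to $1$, the variable $q$ has positive degree. By homogeneity, $\omega\star$ and the $\bbS_\mu$ are Laurent polynomials in $q$. By the Frobenius method for \eqref{eq:ode}, $\MM$ converges for all $q$, locally uniformly away from the hyperplanes $\omega_F-\omega_{F'}\in\Z\setminus\{0\}$.

For $k\in K_T(f^{-1}\bN_a)$, the terms \eqref{eq:coeff} are holomorphic on a fixed ball around $a$. Their sum converges locally uniformly off a hypersurface, hence on the whole ball by the maximum principle. The determinant of the resulting map is nonzero at $a$, by the computation in Proposition~\ref{prop:period}. The map is $\sA$-linear by \eqref{eq:intertwine}.
\end{proof}

\subsection{Symplectic duality}
Let $\mathcal S$ be the direct image of $\C_{\tN}$ on $\bN$. Near $1\in C$, identify $C$ with $\fc$ by $\pi$. For a simple $G$-equivariant perverse sheaf $\cI$ on $\bN$, put
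\[
P(\cI)=\Psi\bigl(\Ext_G^\bullet(\mathcal S,\cI)\otimes\oh\bigr).
\]
This is an analytic module defined near the set $\Lambda/W\subset\fc$ of integral weights. Recall that a Gelfand--Tsetlin module is an $\sA$-module on which $\C[\fc]$ acts locally finitely. It is integral if it is supported on $\Lambda/W$.

\begin{cor}\label{cor:koszul}
Let $(G,\bN)$ and $X$ be arbitrary, and let $m_\cI$ be the total multiplicity of the shifts of $\cI$ in $f_*\C_X$. Near the integral weights,
\[
\bQ(X)\cong\bigoplus_\cI P(\cI)^{\oplus m_\cI}.
\]
As $\cI$ runs over the simple constituents of $\mathcal S$, the germs $P(\cI)$ run over the projective covers of the simple integral Gelfand--Tsetlin modules. The homomorphisms between two of them are $\Ext_G^\bullet(\cI,\cI')\otimes\oh_{\fc,0}$.
\end{cor}

\begin{proof}
By (K2), $\cK(\tN,X)_1=\Ext_G^\bullet(\mathcal S,f_*\C_X)\otimes\oh_{\fc,0}$ as a module over $\cZ_1=\Ext_G^\bullet(\mathcal S,\mathcal S)\otimes\oh_{\fc,0}$. The decomposition theorem splits this module as stated. The indecomposable projective $\cZ_1$-modules are the summands attached to the simple constituents of $\mathcal S$ \cite[\S8.6]{CG}. By Theorem~\ref{thm2}, $\Psi$ is an equivalence near $1$. By \eqref{eq:stalk}, it takes the simple $\cZ_1$-modules to the simple integral Gelfand--Tsetlin modules.
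\end{proof}

\subsection{Examples}

\begin{exmp}
Let $G=\C^\times$ act on $X=\PP^1$ with tangent weights $\pm z$, and take $\omega$ with fixed point values $z$ and $0$. Then
\[
\int_X\Pi(\oh_X)=\frac{\gamma(z)}{z}\sum_{d\ge0}\frac{q^{d+z}}{d!\prod_{j=1}^d(j+z)}-\frac{\gamma(-z)}{z}\sum_{d\ge0}\frac{q^{d}}{d!\prod_{j=1}^d(j-z)} .
\]
At $z=1$, the term $d=0$ of the first sum has polar part $-q/(1-z)$. The term $d=1$ of the second contributes $q/(1-z)$. This is the first cancellation given by the Key Lemma.
\end{exmp}

\begin{exmp}
Let $G_0$ be semisimple and simply connected, and let $G=G_0\times\C^\times$ act on $\bN=\operatorname{Lie}G_0$. The cotangent bundle $X$ of the flag variety is a Springer brane with $\lambda$ generic. By Theorem~\ref{thm3}(a) and \cite[Chapter~7]{CG}, the full endomorphism algebra of the Coulomb branch module $\bQ(X)$ is the affine Hecke algebra, with its centre extended to $\oh_C$.
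\end{exmp}

\begin{exmp}\label{ex:lines}
Let $G=\C^\times$ scale $\bN=\C^2$, and let $X$ and $Y$ be distinct lines through the origin. Then $\bQ(X)\cong\bQ(Y)$. However, $X\times_\bN Y$ is a point, whose class acts by $1-e^{-2\pi iz}$. So $\cK(X,Y)$ is free, while \eqref{eq:functor} is not surjective. Thus the hypothesis in Theorem~\ref{thm3}(b) cannot be dropped.
\end{exmp}

\end{document}
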